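\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{hyperref}
\usepackage[all]{xy}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{{\mathbb C}}
\renewcommand{\P}{\mathbb P}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\Ii}{{\mathcal I}}
\newcommand{\Qq}{{\mathcal Q}}
\newcommand{\Vv}{{\mathcal V}}
\newcommand{\db}{\overline\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Pic}{\operatorname{Pic}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Zeros of Holomorphic Poisson Structures]{Zeros of Holomorphic Poisson Structures on Projective Manifolds}
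\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, if a holomorphic Poisson structure on a projective manifold has a zero, then every closed Poisson subvariety of positive dimension contains a curve of zeros. This settles the rank zero case of a conjecture of Beauville in all dimensions. The main tool is a modification of the K\"ahler-Ricci flow, which produces K\"ahler metrics in which the Poisson bi-vector is arbitrarily small. It also shows that, on a compact K\"ahler Poisson manifold with a zero, every symplectic leaf accumulates at a zero. Examples show that Beauville's conjecture fails in higher rank, and that the theorem fails for general holomorphic Jacobi structures.
\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the zeros of holomorphic Poisson structures. A holomorphic Jacobi structure on a complex manifold $X$, in the sense of Vitagliano and Wade \cite{VW}, consists of a holomorphic line bundle $L\to X$ and a Lie bracket on its holomorphic sections which is a first order differential operator in each entry. Poisson structures are those for which $L=\Oo_X$ and $\{1,-\}=0$. They are given by a holomorphic bi-vector $\Pi$, and $X$ is filtered by the \emph{degeneracy loci} $D_{2k}$, where $\Pi$ has rank at most $2k$. In particular, $D_0$ is the zero locus.

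A count of parameters suggests that $D_0$ should be empty as soon as $\dim X\geq4$. Nevertheless, Bondal \cite{Bon} conjectured that, on a Fano manifold, $\dim D_{2k}\geq 2k+1$ whenever $2k<\dim X$. Beauville \cite[Conjecture 5]{Bea} suggested that positivity should play no role: on a compact Poisson manifold, the locus where the rank equals $s$, if non-empty, should have a component of dimension greater than $s$. For $s=0$ this says that a Poisson structure with one zero has a curve of zeros.

Bondal's conjecture was proved in dimension three by Polishchuk \cite{Pol}, in dimension four by Gualtieri and Pym \cite{GP}, and recently in dimension five by Druel, Pereira, Pym and Touzet \cite{DPPT} (see also \cite{Aza}). These proofs start from the largest degeneracy locus and descend by at most one more step, so they only reach $D_0$ in low dimension. Without the Fano hypothesis, the case of projective threefolds follows from a classification due to Druel \cite{Dr99}, and further special cases are treated in \cite{Dr17}.

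Our main result is Theorem \ref{theor:main}. \emph{Let $\Pi$ be a holomorphic Poisson structure on a connected projective manifold. If $\Pi$ has a zero or, equivalently, if every holomorphic $2$-form annihilates $\Pi$, then every closed Poisson subvariety of positive dimension contains a curve of zeros.} This proves the case $s=0$ of Beauville's conjecture for all projective manifolds, and it contains the case $k=0$ of Bondal's. We do not prove Bondal's conjecture for $k\geq1$. Beauville's conjecture is false for $s=4$ (Example \ref{ex:sp4}), and the theorem does not extend to Jacobi structures (Example \ref{ex:jacobi}).

The difficulty is that symplectic leaves need not be algebraic, and need not carry a transverse invariant measure, so one cannot integrate over them. We get around this in two steps. Firstly, we couple the K\"ahler-Ricci flow to $\Pi$ and show that the norm of $\Pi$ decays, while the K\"ahler class hardly moves (Theorem \ref{theor:small}). This works on every compact K\"ahler manifold. It forces a minimal counterexample to have rank two. Secondly, we exclude rank two. There, algebraic curves in the leaves are ruled out by running the vanishing argument of Bott \cite{Bott} on a fiber power of the family of curves. The following diagram sums up the implications.
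\[
\xymatrix{
\text{$\Pi$ has a zero}\ar@{=>}[r] & \txt{holomorphic $2$-forms\\ annihilate $\Pi$}\ar@{=>}[d]\\
\txt{Poisson subvarieties\\ contain curves of zeros}\ar@{=>}[u] & \txt{$\Pi$ is arbitrarily small\\ in suitable K\"ahler metrics}\ar@{=>}[l]}
\]

Some ingredients come from earlier work. Bott's theorem was first applied to this problem in \cite{Pol}, and classes of type $(0,2k)$ obtained by contracting $\Pi^k$ with a K\"ahler class are used in \cite{DPPT}. The existence proof for our flow follows the usual pattern for the K\"ahler-Ricci flow \cite{Cao}, and the use of an evolving $1$-form potential is reminiscent of the pluriclosed flow \cite{Str}. The alternative between algebraic leaves and flat tangent bundle comes from \cite{Dr18,HP}.

Section \ref{sec:basics} collects definitions and the results that we quote. Section \ref{sec:flow} constructs the K\"ahler metrics. Section \ref{sec:zeros} deals with rank two, proves the main theorem, and ends with examples.

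Manifolds are connected. Repeated indices are summed, and we write $(1,1)$-forms locally as $\omega=i\,g_{a\bar b}\,dz^a\wedge d\bar z^b$.

\section{Basic definitions and results}\label{sec:basics}

\subsection{Poisson subvarieties and null Poisson structures}

Let $\Pi$ be a holomorphic Poisson structure on $X$, and put $\Pi^{ab}=\{z^a,z^b\}$. A closed subvariety is a \emph{Poisson subvariety} if its ideal is preserved by all Hamiltonian vector fields. Its irreducible components, its singular locus and its degeneracy loci are then Poisson subvarieties as well \cite[Section 3]{GP}. So is the Zariski closure of a symplectic leaf. A point is a Poisson subvariety if and only if it is a zero of $\Pi$.

Every $(1,1)$-form $\omega$ determines a $(0,2)$-form
\[
\Pi(\omega):=\tfrac12\,\Pi^{ab}g_{a\bar k}g_{b\bar l}\,d\bar z^k\wedge d\bar z^l ,
\]
which is a constant multiple of the contraction of $\omega^2$ with $\Pi$. Hence, if $\db\omega=0$, then $\db\,\Pi(\omega)=0$, and the Dolbeault class of $\Pi(\omega)$ only depends on that of $\omega$. In dimension $n\geq 2$ there is a constant $c_n\neq0$ such that
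\begin{equation}\label{eq:pair}
\Pi(\omega)\wedge\tau\wedge\omega^{n-2}=c_n\langle\tau,\Pi\rangle\,\omega^n
\end{equation}
for all $(2,0)$-forms $\tau$. For positive $\omega$ this is checked in a unitary frame. It follows for all $\omega$ because both sides are polynomial in $\omega$.

\begin{definition}
A holomorphic Poisson structure $\Pi$ on a compact K\"ahler manifold is \emph{null} if $\langle\tau,\Pi\rangle=0$ for every holomorphic $2$-form $\tau$.
\end{definition}

\begin{lemma}\label{lem:null}
If $\Pi$ has a zero, then it is null. If $\Pi$ is null, then $\Pi(\omega)$ is $\db$-exact for every K\"ahler form $\omega$.
\end{lemma}

\begin{proof}
The function $\langle\tau,\Pi\rangle$ is constant, whence the first claim. By Hodge theory, $\Pi(\omega)$ is $\db$-cohomologous to $\overline\tau$ for some holomorphic $2$-form $\tau$. If $\Pi$ is null, then (\ref{eq:pair}) gives $\int\overline\tau\wedge\tau\wedge\omega^{n-2}=0$, so $\tau=0$.
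\end{proof}

\subsection{Foliations and stable bundles}

In this subsection $Y$ is a normal projective variety of dimension $n\geq3$, $H$ is an ample line bundle on it, and $U\subset Y$ is a smooth open subset with finite complement. Vector bundles on $U$ are algebraic, and are identified with their reflexive extensions to $Y$. Degrees and slope stability refer to $H$.

\begin{theorem}\label{theor:quoted}\
\begin{enumerate}
\item \emph{(\cite[Theorem 1.1]{CP}, with \cite{BDPP}; see also \cite{BM}.)} Let $M$ be a saturated line subsheaf of the tangent bundle of a projective manifold. If $M^{-1}$ is not pseudo-effective, then the leaves of $M$ are algebraic.
\item \emph{(\cite[Proposition 8.4]{Dr18}.)} Let $F\subset TU$ be a foliation whose general leaf is not algebraic. Then there are positive integers $i,j$, with $i/j$ arbitrarily large, such that $H^0(U,S^iF^\ast\otimes H^j)\neq0$.
\item \emph{(\cite[Theorem IV.4.8]{Nak}.)} Let $E$ be a stable rank two bundle with trivial determinant on a smooth projective surface. If the tautological class of $\P(E)$ is pseudo-effective, then either $E$ is nef, or $E$ is the direct image of a line bundle under a connected \'etale double cover.
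\item \emph{(\cite[Theorem 1.18]{DPS}.)} A stable nef vector bundle with trivial determinant on a projective manifold is Hermitian flat.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:test}
Suppose given finitely many vector bundles $V$ on $U$, and countably many non-zero sections of vector bundles on $U$. Then there is a smooth projective surface $S\subset U$, which is a complete intersection of members of linear systems $|H^{d_i}|$, such that
\begin{enumerate}
\item $H^0(U,V)\to H^0(S,V)$ is bijective, and $H^1(Y,V)\to H^1(S,V)$ is injective,
\item $V|_S$ is stable whenever $V$ is,
\item $\pi_1(S)\to\pi_1(U)$ is an isomorphism,
\item none of the given sections vanishes identically on $S$.
\end{enumerate}
We call $S$ a \emph{test surface} for these data.
\end{lemma}

\begin{proof}
Cut successively with very general hypersurfaces of large degree. The first one already avoids $Y\smallsetminus U$. Property (1) follows from the Enriques-Severi-Zariski lemma, which gives $H^i(V\otimes H^{-d})=0$ for $i\leq1$ and $d\gg0$. Property (2) is the restriction theorem for stable sheaves \cite[Theorem 5.2]{Lan}, applied on a resolution. Property (3) is the Lefschetz theorem for quasi-projective manifolds \cite[Part II, Section 5.1]{GM}, and (4) is clear.
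\end{proof}

\section{K\"ahler metrics in which the Poisson bi-vector is small}\label{sec:flow}

In this section $X$ is a compact K\"ahler manifold of dimension $N\geq2$. We denote by $\|\Pi\|_\omega$ the pointwise operator norm of $\Pi^\sharp:T^\ast X\to TX$ in the metric $\omega$.

\subsection{A concave function of the metric}

Let $g=(g_{a\bar b})$ be a positive Hermitian matrix and $p=(p^{ab})$ a skew-symmetric matrix. Denote by $\nu_1\geq\cdots\geq\nu_N$ the singular values of $p$ in a $g$-unitary frame. We say that $(p,g)$ is in \emph{normal form} if $g=I$ and $p$ is block diagonal, with non-zero blocks of the form $\left(\begin{smallmatrix}0&\nu\\-\nu&0\end{smallmatrix}\right)$ in decreasing order. A change of frame always achieves this. In particular $\nu_1=\nu_2$.

Fix $0<\kappa\leq1/4$, and put
\[
s(\nu):=\sqrt{\kappa^2+\nu^2},\qquad \psi(\nu):=s(\nu)-\kappa\log\frac{\kappa+s(\nu)}2,\qquad s_a:=s(\nu_a),
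\]
\[
\Psi(p,g):=\sum_{a=1}^N\psi(\nu_a),\qquad \Phi(p,g):=\kappa\log\det g+\Psi(p,g),\qquad A^{a\bar b}:=\frac{\partial\Phi}{\partial g_{a\bar b}}.
\]
These functions are smooth, because $\psi$ is analytic in $\nu^2$. For an invertible matrix $R$, let $(R\cdot p)^{ab}=R^a_cR^b_dp^{cd}$ and $(R^\ast g)_{a\bar b}=R_a^c\overline{R_b^d}g_{c\bar d}$. Then
\begin{equation}\label{eq:cov}
\Psi(R\cdot p,g)=\Psi(p,R^\ast g).
\end{equation}
We have $\psi(0)>0$ and $\psi'(\nu)=\nu/(\kappa+s(\nu))$. The latter lies in $[0,1]$, and it is at least $1/2$ for $\nu\geq2\kappa$. So $\Psi_0:=\Psi-N\psi(0)$ is non-negative, and
\begin{equation}\label{eq:comp}
\nu_1-2\kappa\leq\Psi_0\leq N\nu_1 .
\end{equation}
Finally, for a skew-symmetric matrix $q$, we write
\[
\Psi'[q]:=\partial_z\Psi,\qquad \Qq[q]:=\partial_z\partial_{\bar z}\Psi,\qquad \dot A^{a\bar b}[q]:=\partial_{\bar z}A^{a\bar b},
\]
where $\Psi$ and $A$ are evaluated at $(p+zq,I)$, and the derivatives are taken at $z=0$.

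\begin{lemma}\label{lem:alg}\
\begin{enumerate}
\item $\Phi$ is concave in $g$. In normal form, $A=\operatorname{diag}(s_1,\ldots,s_N)$.
\item $\Psi(-,I)$ is plurisubharmonic, i.e.~$\Qq\geq0$.
\item If $g=I$ and $q^{ab}=m^a_cp^{cb}+m^b_cp^{ac}$, then $\Psi'[q]=A^{a\bar b}m_a^b-\kappa\, m_a^a$.
\item If $g=I$, then, for every $q$ and every complex matrix $(m_{a\bar b})$,
\[
2\Re\big(\dot A^{a\bar b}[q]\,m_{a\bar b}\big)\leq\Qq[q]+A^{a\bar b}m_{a\bar c}\overline{m_{b\bar c}}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1). We claim that
\begin{equation}\label{eq:min}
\Phi(p,g)=\min_h\Big(h^{a\bar b}g_{a\bar b}+\tfrac14\,p^{ac}\overline{p^{bd}}\,h_{a\bar b}\,g_{c\bar d}+\kappa\log\det h\Big),
\end{equation}
where $h$ runs over positive Hermitian matrices. Both sides change in the same way under a change of frame, so let $g=I$. The expression to be minimized is $\tr h^{-1}+\frac14\tr(Ph)+\kappa\log\det h$, where $P$ is Hermitian with eigenvalues $\nu_a^2$. It tends to $+\infty$ as $h$ leaves compact sets. At a critical point, $b=h^{-1}$ solves $b^2-\kappa b=P/4$, so that $b=\frac12(\kappa+\sqrt{\kappa^2+P})$. Substituting gives (\ref{eq:min}).

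Thus $\Phi$ is a minimum of affine functions of $g$. So it is concave, and its derivative is that of the minimizing affine function. In normal form this derivative is diagonal, with entries $b_a+\nu_a^2/4b_a=s_a$.

(2). Since $\nu\psi'(\nu)=s(\nu)-\kappa$, we have $\psi(\nu)=\psi(0)+\int_0^\infty\log^+(\nu/t)\,s'(t)\,dt$. Here $s'\geq0$, and
\[
\sum_a\log^+(\nu_a/t)=\max_{0\leq k\leq N}\log\|\wedge^k(p/t)\|
\]
is plurisubharmonic in $p$.

(3). Differentiate (\ref{eq:cov}) along $R=I+zm$.

(4). Let $R_a^c=\delta_a^c-z\,m_{a\bar c}$ and $G=R^\ast I$, so that
\[
G_{a\bar b}=\delta_{ab}-z\,m_{a\bar b}-\bar z\,\overline{m_{b\bar a}}+|z|^2m_{a\bar c}\overline{m_{b\bar c}}.
\]
By (\ref{eq:cov}) and (2), the function
\[
\Phi(p+zq,G)=\kappa\log|\det R|^2+\Psi(R\cdot(p+zq),I)
\]
is subharmonic near $z=0$. Applying $\partial_z\partial_{\bar z}$ at $0$ we get
\[
0\leq\Qq[q]-2\Re\big(\dot A^{a\bar b}[q]m_{a\bar b}\big)+A^{a\bar b}m_{a\bar c}\overline{m_{b\bar c}}+\Phi_{gg}(m,m^\ast),
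\]
where $\Phi_{gg}$ is the complex bilinear extension of the Hessian in $g$. Write $m=m_1+im_2$ with $m_1,m_2$ Hermitian. The last term is $\Phi_{gg}(m_1,m_1)+\Phi_{gg}(m_2,m_2)$, which is non-positive by (1).
\end{proof}

\subsection{The flow}

By (\ref{eq:cov}), $\Psi(\Pi,\omega)$ is a well-defined function on $X$. Given a K\"ahler form $\omega_0$, consider the evolution equation
\begin{equation}\label{eq:flow}
\partial_t\omega=-\kappa\Ric(\omega)+i\partial\db\,\Psi(\Pi,\omega),\qquad\omega(0)=\omega_0 .
\end{equation}
Locally, it reads $\partial_tg_{k\bar l}=\partial_k\partial_{\bar l}\Phi(\Pi,g)$. Put $\widehat\omega_t:=\omega_0-\kappa t\Ric(\omega_0)$. We solve (\ref{eq:flow}) in the form $\omega=\widehat\omega_t+i\partial\db\varphi$, where
\begin{equation}\label{eq:scalar}
\partial_t\varphi=w:=\kappa\log\frac{\omega^N}{\omega_0^N}+\Psi(\Pi,\omega),\qquad\varphi(0)=0 .
\end{equation}
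This equation is strictly parabolic, with linearization $\square:=\partial_t-A^{a\bar b}\partial_a\partial_{\bar b}$.

By \emph{normal coordinates}, at a given point and time, we mean holomorphic coordinates in which $(\Pi,g)$ is in normal form and the first spatial derivatives of $g$ vanish. As $\Pi$ is holomorphic and $\partial_k\partial_{\bar l}g_{a\bar b}=\partial_a\partial_{\bar b}g_{k\bar l}$, the chain rule gives, at the center of such coordinates,
\begin{equation}\label{eq:boxg}
(\square g_{k\bar l})\,\xi^k\overline{\xi^l}=\Qq[\xi^k\partial_k\Pi]\geq0\qquad\text{for all }\xi .
\end{equation}
In particular $\square\log\det g\geq0$. The local form of (\ref{eq:flow}) gives $\square\Phi=0$. Hence
\begin{equation}\label{eq:boxPsi}
\square\Psi\leq0 .
\end{equation}

\begin{proposition}\label{prop:exist}
If $\widehat\omega_t\geq\omega_0/2$ for $0\leq t\leq T$, then (\ref{eq:scalar}) has a smooth solution on $[0,T]$.
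\end{proposition}

\begin{proof}
A solution exists for a short time, so it is enough to prove a priori estimates. Constants may depend on $\kappa$ and $T$. Let $g^0$ be the matrix of $\omega_0$, and let $E:=A^{a\bar b}g^0_{a\bar b}$. Since $(\kappa+s_a)/2\leq s_a$, the arithmetic-geometric mean inequality gives
\[
A^{a\bar b}g_{a\bar b}-w=\kappa\log\Big(\frac{\det g^0}{\det g}\prod_a\frac{\kappa+s_a}2\Big)\leq\kappa N\log\frac EN\leq\kappa E .
\]
Therefore
\[
\square\varphi=w-A^{a\bar b}g_{a\bar b}+A^{a\bar b}\widehat g_{a\bar b}\geq E/4,
\]
and $\varphi\geq0$ by the maximum principle. Next, $\square w=\kappa A^{a\bar b}\partial_a\partial_{\bar b}\log\det g^0\leq CE$, so $\square(w-4C\varphi)\leq0$. It follows that $\partial_t\varphi\leq4C\varphi+C'$. Hence $\varphi$ is bounded, and $w$ is bounded above.

Let $\Lambda:=g^{k\bar l}g^0_{k\bar l}$, and let $\nabla^0$ be the Chern connection of $\omega_0$. In normal coordinates, (\ref{eq:boxg}) and a bound on the curvature of $\omega_0$ give
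\[
\square\Lambda\leq-\sum_{a,k}s_a\,\partial_a\partial_{\bar a}g^0_{k\bar k}\leq CE\Lambda-\sum_{a,k}s_a|\nabla^0_a\partial_k|^2_{\omega_0}.
\]
By the Cauchy-Schwarz inequality, $|\partial_a\Lambda|^2\leq\Lambda\sum_k|\nabla^0_a\partial_k|_{\omega_0}^2$. So $\square\log\Lambda\leq CE$, and $\square(\log\Lambda-4C\varphi)\leq0$. This bounds $\omega$ from below. Since $\Psi>0$, the bound on $w$ controls $\omega^N/\omega_0^N$ from above. Thus $\omega$ is uniformly equivalent to $\omega_0$.

In a coordinate ball, $g$ now stays in a compact set $K$ of positive matrices. By concavity, $\Phi(\Pi(z),-)$ agrees on $K$ with the minimum of its tangent affine functions at the points of $K$ (compare \cite{TWWY}). So $\varphi$ is a bounded solution of a uniformly parabolic Bellman equation with smooth coefficients. The interior Evans-Krylov estimate \cite{Kry} bounds its parabolic $C^{2+\alpha}$ norm for $t$ away from $0$. Schauder estimates for (\ref{eq:scalar}) then bound all higher derivatives.
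\end{proof}

\subsection{Decay of the Poisson bi-vector}

The Jacobi identity has not been used so far. It enters in the next statement.

\begin{theorem}\label{theor:small}
Let $\Pi$ be a null Poisson structure on a compact K\"ahler manifold $(X,\omega_0)$. Then there are K\"ahler forms $\omega_j=\omega_0-\frac1j\Ric(\omega_0)+i\partial\db\varphi_j$, defined for large $j$, such that
\[
\max_X\|\Pi\|_{\omega_j}=O(j^{-1/3}).
\]
\end{theorem}

\begin{proof}
Take $T=j$ and $\kappa=j^{-2}$. For large $j$, Proposition \ref{prop:exist} applies. We will show that $\omega_j:=\omega(T)$ has the required property. The idea is to carry a $\db$-primitive of $\Pi(\omega)$ along the flow, and to estimate its norm.

Put $B_{\bar k\bar l}:=\Pi^{ab}g_{a\bar k}g_{b\bar l}$. By Lemma \ref{lem:null}, there is a $(0,1)$-form $\beta_0$, independent of $j$, with $\db\beta_0=\Pi(\omega_0)$. The formula
\[
V^b:=\Pi^{ab}\partial_a\Phi+\kappa\,\partial_a\Pi^{ab}
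\]
defines a global vector field, namely $\kappa$ times the divergence of $\Pi$ with respect to the volume form $e^{\Psi/\kappa}\omega^N$. It satisfies $\partial_{\bar k}V^b=\Pi^{ab}\partial_tg_{a\bar k}$. Since $\omega$ is closed, the $(0,1)$-form $\gamma_{\bar l}:=V^bg_{b\bar l}$ satisfies
\[
\partial_{\bar k}\gamma_{\bar l}-\partial_{\bar l}\gamma_{\bar k}=\partial_tB_{\bar k\bar l}.
\]
Let $\beta':=\beta_0+\int_0^t\gamma$. Solve the linear parabolic equation $\square u=A^{a\bar b}\partial_a\beta'_{\bar b}$ with $u(0)=0$, and put $\beta:=\beta'+\db u$. Then
\begin{equation}\label{eq:beta}
\partial_{\bar k}\beta_{\bar l}-\partial_{\bar l}\beta_{\bar k}=B_{\bar k\bar l},\qquad
\partial_t\beta_{\bar l}=\gamma_{\bar l}+\partial_{\bar l}\big(A^{a\bar b}\partial_a\beta_{\bar b}\big).
\end{equation}

We now compute at the center of normal coordinates. Fix $l$. By the Jacobi identity, the Hamiltonian vector field $\Pi^{cl}\partial_c$ preserves $\Pi$, i.e.
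\[
\Pi^{cl}\partial_c\Pi^{ab}=m^a_c\,\Pi^{cb}+m^b_c\,\Pi^{ac},\qquad\text{where } m^a_c:=\partial_c\Pi^{al}.
\]
As $\partial_c\Phi=\Psi'[\partial_c\Pi]$, Lemma \ref{lem:alg}(3) gives $\Pi^{cl}\partial_c\Phi=A^{a\bar b}\partial_a\Pi^{bl}-\kappa\,\partial_a\Pi^{al}$. Hence
\[
\gamma_{\bar l}=A^{a\bar b}\partial_a\Pi^{bl}=-A^{a\bar b}\partial_aB_{\bar l\bar b}.
\]
Substituting $\partial_{\bar l}\beta_{\bar b}=\partial_{\bar b}\beta_{\bar l}+B_{\bar l\bar b}$ in the second equation of (\ref{eq:beta}), the term $\gamma_{\bar l}$ cancels. We are left with
\[
\square\beta_{\bar l}=(\partial_{\bar l}A^{a\bar b})\,\partial_a\beta_{\bar b}.
\]
Let $|\beta|^2:=g^{k\bar l}\overline{\beta_{\bar k}}\beta_{\bar l}$, and let $q:=\beta_{\bar k}\partial_k\Pi$. Then $\overline{\beta_{\bar l}}\,\partial_{\bar l}A=\dot A[q]$. Using (\ref{eq:boxg}) we find
\[
\square|\beta|^2=-\Qq[q]+2\Re\big(\dot A^{a\bar b}[q]\,\partial_a\beta_{\bar b}\big)-\sum_{a,l}s_a|\partial_a\beta_{\bar l}|^2-\sum_{a,l}s_a|\partial_{\bar a}\beta_{\bar l}|^2 .
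\]
The sum of the first three terms is non-positive, by Lemma \ref{lem:alg}(4). For the last term, notice that $s_1=s_2\geq\nu_1=\|\Pi\|_\omega$, and that $\partial_{\bar1}\beta_{\bar2}-\partial_{\bar2}\beta_{\bar1}=\nu_1$. So
\[
\square|\beta|^2\leq-\tfrac12\|\Pi\|_\omega^3 .
\]
By (\ref{eq:boxPsi}), $\square(\Psi_0^3)\leq0$. Together with (\ref{eq:comp}), this yields
\[
\square\big(t\,\Psi_0^3+2N^3|\beta|^2\big)\leq\Psi_0^3-N^3\|\Pi\|_\omega^3\leq0 .
\]
By the maximum principle, $T\,\Psi_0^3\leq2N^3\max|\beta_0|^2_{\omega_0}$ at time $T$. The theorem now follows from (\ref{eq:comp}).
\end{proof}

\subsection{Two consequences}

The first consequence concerns arbitrary closed sets, not only subvarieties.

\begin{corollary}\label{cor:minimal}
Let $\Pi$ be a null Poisson structure on a compact K\"ahler manifold. Then the closure of every symplectic leaf, in the classical topology, contains a zero. In particular, a Poisson structure is null if and only if it has a zero.
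\end{corollary}

\begin{proof}
The closure $K$ of a leaf is a union of leaves. Let $x_j$ be a minimum point of $\varphi_j$ on $K$. On the tangent space to the leaf at $x_j$ we have $i\partial\db\varphi_j\geq0$, hence $\omega_j\geq\omega_0/2$. So $\|\Pi(x_j)\|_{\omega_0}\leq2\|\Pi(x_j)\|_{\omega_j}\to0$, and every limit point of the $x_j$ is a zero.
\end{proof}

\begin{corollary}\label{cor:rank}
Let $\Pi$ be a null Poisson structure on a projective manifold, and let $Y$ be an irreducible Poisson subvariety. Suppose that, outside a finite set, $Y$ is smooth and $\Pi|_Y$ has constant rank $2r$. Then $r\leq1$.
\end{corollary}

\begin{proof}
Suppose that $r\geq2$, and let $n=\dim Y$. A general hyperplane section $D$ of $Y$ is smooth and avoids the finite set. Put $\varepsilon_j:=\max\|\Pi\|_{\omega_j}$.

Let $x\in D$. Choose a basis $e_1,\ldots,e_{2r}$ of the tangent space to the leaf at $x$ which is orthonormal for $\omega_0$ and orthogonal for $\omega_j$. Order it so that the numbers $\mu_a:=|e_a|^2_{\omega_j}$ decrease. In this basis $|\Pi^{ab}|\sqrt{\mu_a\mu_b}\leq\varepsilon_j$ for all $a,b$. An invertible matrix of size $2r$ has no zero block of size $r+1$. So, by compactness, $\max_{a,b\leq r+1}|\Pi^{ab}|\geq c$, where $c>0$ depends neither on $x$ nor on the orthonormal basis. It follows that $\mu_{r+1}\leq\varepsilon_j/c$.

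The span of $e_{r+1},\ldots,e_{2r}$ has dimension at least two, so it meets the hyperplane $T_xD\subset T_xY$ non-trivially. Hence the smallest eigenvalue of $\omega_j|_D$ with respect to $\omega_0|_D$ is at most $\varepsilon_j/c$, and
\[
\int_D\omega_j^{n-1}\leq\frac{(n-1)\varepsilon_j}c\int_D\omega_j^{n-2}\wedge\omega_0 .
\]
Both integrals only depend on cohomology classes, and both tend to $\int_D\omega_0^{n-1}>0$. Since $\varepsilon_j\to0$, this is a contradiction.
\end{proof}

\section{Curves of zeros}\label{sec:zeros}

\subsection{Poisson varieties of rank two}

The following definition lists the properties of a minimal counterexample.

\begin{definition}\label{def:exc}
An \emph{exceptional Poisson variety} is a normal projective variety $Y$ of dimension $n\geq2$, equipped with an ample line bundle $H$, a smooth open subset $U$ with finite complement $Z$, and an algebraic Poisson structure $\Pi$ of constant rank two on $U$, such that
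\begin{enumerate}
\item every symplectic leaf is Zariski dense,
\item $H$ has a Hermitian metric, flat near $Z$, whose Chern form $\eta$ satisfies $\Pi(\eta)=\db\beta$ for some smooth $(0,1)$-form $\beta$ with compact support in $U$.
\end{enumerate}
\end{definition}

Our aim is to show that there are none (Proposition \ref{prop:none}). Until then, we fix one. Notice that $U$ may be replaced with any connected finite \'etale cover, and $Y$ with its normalization in the cover.

Let $\mu:\widehat Y\to Y$ be a projective resolution which is an isomorphism over $U$. Forms with compact support in $U$ extend by zero to $\widehat Y$. In particular $\int_U\eta^n>0$. Let $F\subset TU$ be the symplectic foliation, $\sigma\in H^0(U,\wedge^2F^\ast)$ the leaf-wise form with $\langle\sigma,\Pi\rangle=1$, and $N^\ast\subset\Omega^1_U$ the conormal bundle, which has rank $n-2$. Denote by $\Ii$ the ideal of smooth forms generated by $N^\ast$. Then $\db\Ii\subset\Ii$ and $\Ii^{n-1}=0$.

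\begin{lemma}\label{lem:curves}
We have $n\geq3$, and $F$ contains no foliation by algebraic curves.
\end{lemma}

\begin{proof}
Extend $\sigma$ to a smooth $(2,0)$-form $\widehat\sigma$ on $U$. Then $\db\widehat\sigma\in\Ii$. Since $F$ has rank two, $\eta^2\equiv2\,\widehat\sigma\wedge\Pi(\eta)$ modulo $\Ii$. So the form
\[
\Theta:=\eta^2-2\,\db(\widehat\sigma\wedge\beta)
\]
lies in $\Ii$. It has compact support in $U$, and it represents $c_1(\mu^\ast H)^2$ in the Dolbeault cohomology of $\widehat Y$. If $n=2$, then $\Theta=0$, which is absurd.

Suppose that $F$ contains a foliation by algebraic curves, and put $m:=n-1$. Then there are a projective manifold $\Gamma$, a birational morphism $e:\Gamma\to\widehat Y$, and a morphism $f:\Gamma\to B$ onto a projective manifold of dimension $m$, whose general fiber is a connected curve tangent to $F$. Since $F$ is involutive, the line $df(F_x)$ is constant along a dense open subset of a general fiber $f^{-1}(b)$. On this subset, $N^\ast$ is therefore the pull-back of a fixed subspace $N_b^\ast\subset T^\ast_bB$ of dimension $m-1$.

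Let $W$ be a resolution of the component of $\Gamma\times_B\cdots\times_B\Gamma$ ($m$ factors) which dominates $B$. It has dimension $2m$, and it comes with $m$ maps $e_i:W\to\widehat Y$. At a general point of $W$, lying over $b$, each of the forms $e_i^\ast\Theta$ belongs to the ideal generated by $N_b^\ast$. There are $m$ of them, so their product vanishes. By Stokes' theorem,
\[
\int_We_1^\ast\omega^2\wedge\cdots\wedge e_m^\ast\omega^2=0
\]
for every closed $(1,1)$-form $\omega$ in $c_1(\mu^\ast H)$.

Choose $\omega$ semipositive, and positive on $U$. Then the integrand is non-negative. Near a general point of $W$ we have coordinates $b_1,\ldots,b_m,z_1,\ldots,z_m$, where $z_i$ is a fiber coordinate on the $i$-th factor. There, $e_i^\ast\omega$ dominates a positive multiple of $\sqrt{-1}\,(db_i\wedge d\bar b_i+dz_i\wedge d\bar z_i)$ (no summation). So the integrand is strictly positive at such a point, a contradiction.
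\end{proof}

\begin{lemma}\label{lem:forms}
Every holomorphic $2$-form $\tau$ on $U$ annihilates $\Pi$.
\end{lemma}

\begin{proof}
The function $\langle\tau,\Pi\rangle$ extends to the normal variety $Y$, so it is constant. Now integrate (\ref{eq:pair}) with $\omega=\eta$, and use that $\Pi(\eta)=\db\beta$.
\end{proof}

\subsection{Subsheaves that lift to the gauge algebroid}

Let $M\subset F$ be a locally free subsheaf. Contraction with $\eta$ defines a $\db$-closed $(0,1)$-form $\eta_M$ with values in $M^\ast$. We say that $M$ is \emph{liftable} if $\eta_M$ is $\db$-exact on $U$. Since $\eta$ represents the Atiyah class of $H$ up to a constant, this means that $M\to TU$ lifts to the holomorphic gauge algebroid $DH$ of \cite{VW}. In other words, $H$ has a holomorphic partial connection along $M$.

\begin{lemma}\label{lem:bott}\
\begin{enumerate}
\item $F$ is not liftable.
\item Let $v$ be a holomorphic vector field on $U$ such that $\iota_v\eta$ is $\db$-exact. Then $v$ is tangent to $F$ at some point of $U$.
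\end{enumerate}
\end{lemma}

\begin{proof}
(1). Otherwise $\eta-\db\gamma\in\Ii$ for some $(1,0)$-form $\gamma$. So $\eta^{n-1}$ is $\db$-exact on $U$. But its integral over a smooth ample divisor contained in $U$ is positive.

(2). Let $\iota_v\eta=\db h$, and suppose that $v$ is nowhere tangent to $F$. Choose a smooth section $\gamma$ of $N^\ast$ with $\gamma(v)=h$. The $(1,1)$-form $\eta+\db\gamma$ is annihilated by $v$, so $(\eta+\db\gamma)^n=0$. Expand this power. The term $(\db\gamma)^n$ lies in $\Ii^n=0$. Every mixed term contains a factor $\eta$, so it is $\db$ of a form with compact support. Hence $\int_U\eta^n=0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:line}
Let $M\subset F$ be a saturated line subsheaf of non-negative degree. Then $M$ is Hermitian flat, and it is not liftable.
\end{lemma}

\begin{proof}
Let $\widehat M\subset T\widehat Y$ be the saturated extension of $M$. By Lemma \ref{lem:curves} and Theorem \ref{theor:quoted}(1), $c_1(\widehat M^{-1})$ contains a closed positive current. Its intersection number with $c_1(\mu^\ast H)^{n-1}$ is $-\deg M\leq0$, so it has no mass on $U$. By the support theorem, it is a real combination of exceptional divisors. As $c_1(\widehat M)$ is rational, it is also a rational combination of their classes. Hence some power $M^k$, $k>0$, is the restriction of an element of $\Pic^0(\widehat Y)$. In particular, $M$ is Hermitian flat.

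Suppose that $M$ is liftable. The group $\Pic^0(\widehat Y)$ is divisible. So, after a finite \'etale cover of $U$, we may assume that $M$ is either trivial, or a non-torsion bundle on $U$ extending to an element of $\Pic^0(\widehat Y)$. We may also assume that $H$ is very ample. Let $v\in H^0(U,F\otimes M^{-1})$ be the inclusion, and let $\Delta:H\to H\otimes M^{-1}$ be the partial connection, whose symbol is $v$.

\emph{Suppose that $M$ is trivial.} Then $\Delta$ acts on $H^0(U,H)=H^0(Y,H)$. So $v$ generates a one-parameter group of projective transformations, which preserve $Y$ and $F$. Its Zariski closure $G$ preserves $Y$ and $F$ as well. Let $v'$ be in the Lie algebra of $G$. Since $[v',F]\subset F$, the locus in $U$ where $v'$ is tangent to $F$ is a Zariski closed union of leaves. It is non-empty by Lemma \ref{lem:bott}(2), as $v'$ lifts to $H$. Leaves being Zariski dense, it is all of $U$. So the orbits of $G$, which are algebraic, are tangent to $F$. If the general orbit is a surface, then some leaf is not Zariski dense, because $n\geq3$. If it is a curve, we contradict Lemma \ref{lem:curves}.

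\emph{Suppose that $M$ is not torsion.} Plurisubharmonic functions on a punctured normal germ of dimension at least two are bounded above near the puncture \cite{GR}. Applying this to norms of sections, we see that holomorphic sections of $M^k$ and of $H\otimes M^k$ over $U$ extend to $\widehat Y$. In particular $H^0(U,M^k)=0$ for $k\neq0$.

Let $a:\widehat Y\to A$ be the Albanese map, so that $M=a^\ast M_A$ for a Hermitian flat line bundle $M_A$. The components of $da(v)$ are sections of $M^{-1}$, so they vanish. Hence $\Delta$ is linear over functions pulled back from $A$. Twisting it by powers of $M_A$, we get maps $W_k\to W_{k+1}$, where
\[
W_k:=H^0(U,H\otimes M^{-k})=H^0(\widehat Y,\mu^\ast H\otimes M^{-k}).
\]
Let $\Vv\subset a_\ast\mu^\ast H$ be the sum of the images of the sheaves $W_k\otimes M_A^k$, for $k\geq0$. It is a torsion-free coherent sheaf on $a(\widehat Y)$, and $\Delta$ induces an $\Oo$-linear map $\Vv\to\Vv\otimes M_A^{-1}$. The coefficients of the characteristic polynomial of this map are rational sections of the bundles $M_A^{-k}$, $k>0$. They are locally integral over the structure sheaf of $a(\widehat Y)$, because $\Vv$ is coherent. So they pull back to holomorphic sections of $M^{-k}$ on $\widehat Y$, and they vanish. Thus some power of $\Delta$ kills $W_0=H^0(Y,H)$.

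Now parametrize a leaf of $M$ by a local flat frame of $M$, and trivialize $H$ along it by a $\Delta$-parallel frame. Then all sections of $H$ become polynomials in the parameter. So the leaves of $M$ are algebraic, which contradicts Lemma \ref{lem:curves}.
\end{proof}

\begin{lemma}\label{lem:retract}
Let $M\subset F$ be a locally free subsheaf which is not liftable, and whose endomorphisms are scalar. Suppose that $M|_S$ is Hermitian flat, where $S$ is a test surface for $M^\ast$ and $\Omega^1_U\otimes M$. Then there is a holomorphic map $\theta:TU\to M$ which is the identity on $M$.
\end{lemma}

\begin{proof}
Since $\eta_M$ has compact support, its class comes from $H^1(Y,M^\ast)$. It is non-zero on $U$. So it is non-zero on $S$, by Lemma \ref{lem:test}(1). By Hodge theory with unitary coefficients, there is $\theta\in H^0(S,\Omega^1_S\otimes M)$ such that
\begin{equation}\label{eq:theta}
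\int_S\langle\theta\wedge\eta_M\rangle\wedge\eta\neq0 ,
\end{equation}
namely the conjugate of the harmonic representative. The conormal bundle of $S$ is a sum of bundles $H^{-d_i}$, and $H^1(S,M\otimes H^{-d_i})=0$ by the Kodaira-Nakano theorem. So $\theta$ lifts to a section of $\Omega_U^1\otimes M$ over $S$, which extends to $U$ by Lemma \ref{lem:test}(1).

The form $\langle\theta\wedge\eta_M\rangle$ is now $\db$-closed, with compact support in $U$. Since $S$ is a complete intersection, (\ref{eq:theta}) is a multiple of $\int_U\langle\theta\wedge\eta_M\rangle\wedge\eta^{n-1}$. Pointwise,
\[
n\,\langle\theta\wedge\eta_M\rangle\wedge\eta^{n-1}=\tr(\theta|_M)\,\eta^n .
\]
Hence the scalar endomorphism $\theta|_M$ is non-zero, and it is enough to rescale $\theta$.
\end{proof}

\begin{proposition}\label{prop:none}
There are no exceptional Poisson varieties.
\end{proposition}

\begin{proof}
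The determinant of $F$ is trivial. We distinguish two cases.

Firstly, suppose that $F$ is not stable on some connected finite \'etale cover of $U$, and pass to this cover. Then $F$ has a saturated line subsheaf $M_1$ of non-negative degree. By Lemmas \ref{lem:line} and \ref{lem:retract}, $M_1$ is flat, and there is a retraction $\theta_1:TU\to M_1$. So $F=M_1\oplus M_2$, where $M_2:=F\cap\ker\theta_1\cong M_1^{-1}$ has degree zero. The same lemmas give a retraction $\theta_2:TU\to M_2$. Then $\theta_1\wedge\theta_2$ is a holomorphic $2$-form which is non-zero on $F$. This contradicts Lemma \ref{lem:forms}.

Secondly, suppose that $F$ is stable on every such cover. The leaves of $F$ are not algebraic, as they are Zariski dense and $n\geq3$. So Theorem \ref{theor:quoted}(2) provides a sequence of non-zero sections of $S^iF^\ast\otimes H^j\cong S^iF\otimes H^j$, with $i/j\to\infty$. There are finitely many line bundles $P$ of order two on $U$. Choose a test surface $S$ for these sections and for the bundles $F$, $F^\ast$, $\Omega^1_U\otimes F$ and $\operatorname{End}F\otimes P$. Then $F|_S$ is stable and its tautological class is pseudo-effective, so Theorem \ref{theor:quoted}(3) applies.

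If $F|_S$ is a direct image under an \'etale double cover, then $F|_S\cong F|_S\otimes P$ for a line bundle $P$ of order two on $S$. By Lemma \ref{lem:test}(3) and (1), $P$ extends to $U$, and the isomorphism extends to a non-zero map $F\to F\otimes P$. On the double cover of $U$ defined by $P$, this map becomes an endomorphism of $F$ which changes sign under the deck involution. It is not scalar, which contradicts stability.

Hence $F|_S$ is nef, and it is Hermitian flat by Theorem \ref{theor:quoted}(4). By Lemmas \ref{lem:bott}(1) and \ref{lem:retract}, there is a retraction $\theta:TU\to F$. Then $\langle\theta^\ast\sigma,\Pi\rangle=1$, which contradicts Lemma \ref{lem:forms}.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{theor:main}
Let $\Pi$ be a holomorphic Poisson structure on a projective manifold $X$ of positive dimension. The following conditions are equivalent:
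\begin{enumerate}
\item $\Pi$ has a zero,
\item every holomorphic $2$-form on $X$ annihilates $\Pi$,
\item every closed Poisson subvariety of positive dimension contains a curve on which $\Pi$ vanishes.
\end{enumerate}
\end{theorem}

\begin{proof}
The implication $(1)\Rightarrow(2)$ is in Lemma \ref{lem:null}, and $(3)\Rightarrow(1)$ is obvious.

$(2)\Rightarrow(3)$. Suppose that some Poisson subvariety of positive dimension contains only finitely many zeros. Choose an irreducible one, $Y_0$, of minimal dimension. Then every proper Poisson subvariety of $Y_0$ is finite, hence it consists of zeros. Apply this to the singular locus, to the locus where the rank drops, and to Zariski closures of leaves. We find that $U:=Y_0\smallsetminus D_0$ is smooth, that $\Pi$ has constant positive rank on $U$, and that every leaf in $U$ is Zariski dense. By Corollary \ref{cor:rank}, the rank is two.

Let $H$ be an ample line bundle on $X$. Choose a Hermitian metric on it which is flat near the finite set $Y_0\cap D_0$, and let $\eta$ be its Chern form. It differs from a K\"ahler form by a $\partial\db$-exact form. So $\Pi(\eta)=\db\beta$ on $X$, by Lemma \ref{lem:null}. In a small ball around each point of $Y_0\cap D_0$, the form $\beta$ is $\db$-closed, hence $\db$-exact. Subtracting $\db$ of a smooth function, we can make $\beta$ vanish near these points. Since $\Pi$ is tangent to $U$, the identity $\Pi(\eta)=\db\beta$ restricts to $U$. Thus the normalization of $Y_0$ is an exceptional Poisson variety, which contradicts Proposition \ref{prop:none}.
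\end{proof}

\begin{corollary}
Let $X$ be a projective manifold of positive dimension with $h^{2,0}(X)=0$, for instance a rationally connected one. Then every holomorphic Poisson structure on $X$ vanishes along a curve, and the Zariski closure of every leaf of positive dimension contains such a curve.
\end{corollary}

We conclude with three examples showing the limits of Theorem \ref{theor:main}.

\begin{example}
One cannot ask for more than a curve. The Poisson structure of Fe\u{\i}gin and Odesski\u{\i} attached to an elliptic normal curve in $\P^{2m}$ vanishes exactly along that curve \cite[Section 8]{GP}.
\end{example}

\begin{example}\label{ex:sp4}
Beauville's conjecture fails for $s=4$. Let $\mathfrak g=\mathfrak{sp}_4(\C)$. The Lie-Poisson bi-vector on $\mathfrak g^\ast$ is a sum of wedge products of a linear vector field with a constant one. So it extends to $\P^{10}=\P(\mathfrak g^\ast\oplus\C)$, and it vanishes on the hyperplane at infinity. The four nilpotent orbits have dimensions $0,4,6,8$. The centralizer of any other element lies in a proper Levi subalgebra, so its orbit has dimension at least $6$. Hence the locus where the rank equals $4$ is the minimal nilpotent orbit, which has dimension exactly $4$. This does not affect Bondal's conjecture, because $D_4$ contains the hyperplane at infinity.
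\end{example}

\begin{example}\label{ex:jacobi}
A holomorphic Jacobi structure on a projective manifold can have a single zero. For a complex Lie algebra $\mathfrak g$, the line bundle $\Oo(1)$ on the space of lines in $\mathfrak g^\ast$ carries a Jacobi structure, whose Poissonization is the Lie-Poisson structure on $\mathfrak g^\ast\smallsetminus\{0\}$ \cite{VW}. It vanishes at a line if and only if that line annihilates $[\mathfrak g,\mathfrak g]$. For $\mathfrak g=\mathfrak{gl}_2(\C)$ we get a Jacobi structure on $\P^3$ with exactly one zero.
\end{example}

\end{document}
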